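\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Simplicial volume and the volume of CAT$(-1)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v_n$ denote the volume of the regular ideal simplex in $\bH^n$. We
prove that every compact, geodesically complete, locally CAT$(-1)$
oriented $n$--pseudomanifold $Y$ satisfies $\Vol(Y)\leq v_n\|Y\|$, as
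conjectured by Yamaguchi in 1997. For a closed Riemannian manifold with
sectional curvature at most $-1$, we show that equality holds only in
constant curvature $-1$. Thus the Gromov--Thurston formula for the
simplicial volume of a hyperbolic manifold is the extreme case of a
comparison theorem.

The main step extends the theorem of Haagerup and Munkholm to variable
curvature. We construct a straightening whose simplices have no more
volume than ideal hyperbolic ones.
\end{abstract}

\maketitle

\section{Introduction}
The simplicial volume $\|M\|$ of a closed oriented $n$--manifold is the
infimal $l^1$--norm of a real fundamental cycle. Throughout, $n\geq2$,
and all manifolds and pseudomanifolds are connected. When $M$ is
hyperbolic, Gromov and Thurston \cite{Gr,Th} proved that
\begin{equation}\label{e:GT}
\Vol(M)=v_n\|M\|,
\end{equation}
where $v_n$ is the volume of the regular ideal simplex in $\bH^n$. One
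half of \eqref{e:GT} survives under an upper curvature bound, with a
worse constant. If the sectional curvatures satisfy $K\leq-1$, then
Thurston's straightening argument, as quantified by Inoue and Yano
\cite{IY}, gives
\begin{equation}\label{e:IY}
\Vol(M)\leq\frac{\pi}{(n-1)!}\|M\|.
\end{equation}
Yamaguchi extended \eqref{e:IY} to singular spaces, with $\Vol$ the
$n$--dimensional Hausdorff measure. He proposed that the hyperbolic
constant should still be valid there.

\begin{conjecture}[Yamaguchi \cite{Ya}; see also {\cite[Section 1]{FM2}}]\label{c:yam}
If $Y$ is a compact, geodesically complete, locally CAT$(-1)$ oriented
$n$--pseudomanifold, then $\Vol(Y)\leq v_n\|Y\|$.
\end{conjecture}

The known results are as follows.
\begin{itemize}
\item For $n=2$ the two constants agree, since $v_2=\pi$. For large $n$
  one has $v_n\sim e\sqrt n/n!$ (see \cite{HM}), so their ratio is
  unbounded.
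\item Besson, Courtois and Gallot \cite{BCG99} proved that a closed
  hyperbolic manifold of dimension $n\geq3$ has maximal volume among
  the homotopy equivalent Riemannian manifolds with $K\leq-1$, and that
  the maximum is attained only in constant curvature. This settles the
  conjecture for Riemannian manifolds of hyperbolic homotopy type. By
  geometrization, it covers all Riemannian $3$--manifolds.
\item In every dimension $n\geq4$ there are negatively curved manifolds
  of other homotopy types \cite{GT,On}. To our knowledge the conjecture
  was open in each of these dimensions, even for smooth metrics.
\item The constant in \eqref{e:GT} comes from the theorem of Haagerup
  and Munkholm \cite{HM} that no geodesic simplex in $\bH^n$ has volume
  greater than $v_n$. There is no direct way to transfer this to a
  CAT$(-1)$ space, since the distances among $n+1$ points need not be
  realized in any hyperbolic space.
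\end{itemize}

We prove the conjecture, and determine the case of equality for
Riemannian metrics.

\begin{theorem}\label{t:main}
Let $Y$ be a compact, geodesically complete, locally CAT$(-1)$ oriented
$n$--pseudomanifold. Then
\[ \Vol(Y)\leq v_n\|Y\|. \]
\end{theorem}

\begin{theorem}\label{t:rigid}
Let $M$ be a closed oriented Riemannian $n$--manifold with $K\leq-1$.
Then $\Vol(M)\leq v_n\|M\|$, with equality if and only if $K\equiv-1$.
\end{theorem}

Both rest on an estimate for a single simplex, which we now describe.

\begin{definition}\label{d:bar}
Let $x_0,\ldots,x_k$ be points of a proper CAT$(-1)$ space $X$. The
\emph{barycentric simplex} $\sigma\co\Delta^k\to X$ with these vertices
sends $t=(t_0,\ldots,t_k)$ to the point which minimizes
\[ F_t=\sum_{i=0}^k t_i\,e^{d(\cdot,x_i)}. \]
A point $x\in X$ is \emph{regular} if its tangent cone $T_x$ is
isometric to a Euclidean space. Suppose $x$ is regular and is not a
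vertex, and let $u_i\in T_x$ be the unit vector pointing to $x_i$.
Identify $T_x$ with a tangent space of hyperbolic space. The
\emph{model simplex} $S_x$ is the ideal simplex spanned by the endpoints
of the hyperbolic rays with initial vectors $u_0,\ldots,u_k$.
\end{definition}

We write $\Vol(S_x)$ for the $k$--dimensional volume of $S_x$, which is
zero if $S_x$ is degenerate. We write $\Vol(\sigma)$ for the
$k$--dimensional Hausdorff measure $\cH^k$ of the image of $\sigma$,
counted with multiplicity.

\begin{theorem}\label{t:simplex}
Let $\sigma$ be a barycentric $k$--simplex in a proper CAT$(-1)$ space
$X$, with $k\geq2$. Suppose that $\cH^k$--almost every point of
$\sigma(\Delta^k)$ is regular. Then
\[ \Vol(\sigma)\leq\sup_x\Vol(S_x)\leq v_k, \]
where $x$ ranges over the regular points of $\sigma(\Delta^k)$ other
than the vertices, and an empty supremum is zero.
\end{theorem}

The hypothesis holds if $X$ is a Riemannian manifold of any dimension.
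It also holds if $X$ is geodesically complete and $k$--dimensional.

Here is the idea of the proof. Put $\Phi(t)=\min F_t$. The Jacobian of
$\sigma$ at $t$ is at most $D(\sigma(t))/\Phi(t)^{k+1}$, where $D(x)$ is
a determinant attached to $S_x$. This quantity is the Jacobian of the
model $S_{\sigma(t)}$ at the same parameter $t$. The model changes with
$t$, so its integral is not the volume of any one hyperbolic simplex.
However, $\Phi$ dominates the corresponding function of \emph{every}
model, at \emph{every} parameter. We may therefore freeze the model at a
point where $D$ is largest, and apply the Haagerup--Munkholm theorem to
that one simplex.

In the Riemannian case the argument gives more. For a unit tangent
vector $u$, let $\kappa(u)$ be the product of the principal curvatures
of the horosphere determined by $u$, at the foot of $u$. If $K\leq-1$
then $\kappa\geq1$. Let $\kappa_{\min}(p)$ be the minimum of $\kappa$
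over the unit vectors at $p$.

\begin{theorem}\label{t:horo}
Let $M$ be a closed oriented Riemannian $n$--manifold with $K\leq-1$.
Then
\[ \int_M\kappa_{\min}\,d\Vol\leq v_n\|M\|. \]
\end{theorem}

We give three applications. The first concerns the $2\pi$--fillings of
Fujiwara and Manning \cite{FM1}. These are closed pseudomanifolds
obtained from a hyperbolic manifold by collapsing subtori in its cusps,
and many of them admit locally CAT$(-1)$ metrics. Thurston's theorem
that Dehn filling does not increase volume was generalized in
\cite{FM2} as a statement about simplicial volume. We can now state it
for volume itself.

\begin{corollary}\label{c:fill}
Let $Y$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item If $Y$ is homeomorphic to a $2\pi$--filling of an oriented finite
  volume hyperbolic $n$--manifold $V$ with torus cusps, then
  $\Vol(Y)\leq\Vol(V)$.
\item If $N$ is a closed oriented hyperbolic $n$--manifold and
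  $f\co N\to Y$ satisfies $f_*[N]=d\,[Y]$, then
  $|d|\,\Vol(Y)\leq\Vol(N)$.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first case $v_n\|Y\|\leq\Vol(V)$ by the main theorem of
\cite{FM2}. In the second, $|d|\,\|Y\|\leq\|N\|=\Vol(N)/v_n$. Now apply
Theorem \ref{t:main}.
\end{proof}

For Riemannian $Y$ the second statement is contained in \cite{BCG99}.
The next corollary bounds the Gromov norm in every degree.

\begin{corollary}\label{c:forms}
Let $M$ be a complete Riemannian manifold with $K\leq-1$, and let
$\beta$ be a closed $k$--form of comass at most $1$, with $k\geq2$. Then
$|\int_\alpha\beta|\leq v_k\|\alpha\|$ for all $\alpha\in H_k(M;\bR)$.
\end{corollary}
\begin{proof}
Straighten a cycle representing $\alpha$, as in Subsection
\ref{ss:bar}. The result is a Lipschitz cycle of no greater norm. By
Theorem \ref{t:simplex}, the integral of $\beta$ over each of its
simplices has absolute value at most $v_k$.
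\end{proof}

\begin{corollary}\label{c:complex}
A closed complex hyperbolic manifold $M$ of real dimension $n\geq4$,
with $-4\leq K\leq-1$, satisfies $\|M\|\geq2\Vol(M)/v_n$. If $n=4$, then
$\|M\|>12.2\,\chi(M)$.
\end{corollary}
\begin{proof}
One principal curvature of each horosphere is $2$ and the others are
$1$, so $\kappa\equiv2$ in Theorem \ref{t:horo}. For $n=4$, Hirzebruch
proportionality gives $\Vol(M)=\frac{\pi^2}{6}\chi(M)$, and
$v_4=\frac{10\pi}{3}\arcsin\frac13-\frac{\pi^2}{3}=0.2688\ldots$ by
\cite{HM}.
\end{proof}

For comparison, Pieters \cite{Pi} obtained
$\frac{16}{3}\chi(M)\leq\|M\|\leq24\chi(M)$ when $n=4$.

\begin{remark}
Simplices made of barycenters were used by Kleiner \cite{Kl} in spaces
with an upper curvature bound. Lafont and Schmidt \cite{LS}, and later
Connell and Wang \cite{CW}, used them to bound simplicial volume from
below, following the barycenter method of \cite{BCG95}. Barycenters
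defined by exponential weights appear in work of Biswas \cite{Bi}. The
Jacobian estimate in Appendix \ref{a:thin}, needed only for the case of
equality, is of the type found in \cite{BCG95,LS}. What is new here is
the comparison with a single model simplex.
\end{remark}

Fujiwara and Manning \cite[Question 1.1]{FM2} ask whether, for $n\geq4$,
only finitely many homotopy types of closed negatively curved
$n$--manifolds have simplicial volume below a given bound. Our results
do not decide this. We also leave open the case of equality for singular
metrics. A one-point union of two closed hyperbolic manifolds attains
equality in Theorem \ref{t:main}, so some restriction is needed.

\begin{question}
Suppose that $Y$ is a topological manifold and that equality holds in
Theorem \ref{t:main}. Must $Y$ be hyperbolic?
\end{question}

\subsection{Outline}
Section \ref{s:prelim} collects the results we quote and establishes the
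basic properties of barycentric simplices. Theorems \ref{t:simplex} and
\ref{t:main} are proved in Section \ref{s:main}. Section \ref{s:riem}
treats Riemannian metrics, and contains the proofs of Theorems
\ref{t:horo} and \ref{t:rigid}. The latter uses an estimate for the thin
part of a simplex, which is given in Appendix \ref{a:thin}.

\section{Simplicial volume and straightening}\label{s:prelim}
In this section we fix notation and construct the straightening. Our
reference for CAT$(-1)$ spaces is \cite{BH}. All metrics on the spaces
under study are length metrics.

\subsection{Gromov norms}
For $\alpha\in H_n(Y;\bR)$, the \emph{Gromov norm} $\|\alpha\|$ is the
infimum of $\sum|a_j|$ over the singular cycles $\sum a_j\tau_j$
representing $\alpha$.

Pseudomanifolds are understood in the sense of
\cite[Definition 2.1]{Ya}, which is recalled in
\cite[Section 2.1]{FM2}. We use only the following properties. A compact
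oriented $n$--pseudomanifold $Y$ has a closed subset $S$ of topological
dimension at most $n-1$ whose complement is an oriented $n$--manifold.
It also has a fundamental class $[Y]\in H_n(Y)$, which restricts to the
orientation at every point of $Y\smallsetminus S$
\cite[Proposition 2.2]{Ya}. By definition, $\|Y\|$ is the Gromov norm of
$[Y]$.

\subsection{Volume}
We need three known results. The first is due to Milnor for $k=3$.

\begin{theorem}[Haagerup--Munkholm \cite{HM}]\label{t:HM}
For $k\geq2$, every ideal geodesic simplex in $\bH^k$ has volume at most
$v_k$.
\end{theorem}

The second is part of the structure theory of Lytchak and Nagano.

\begin{theorem}[{\cite[Theorems 1.1--1.3]{LN}}]\label{t:LN}
Let $X$ be a separable, locally compact, geodesically complete space
with curvature bounded above. Then $\dim X$ is the supremum of the
dimensions of the open subsets of $X$ homeomorphic to Euclidean balls.
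If $\dim X=n<\infty$, then $\cH^n$--almost every point has a
neighborhood homeomorphic to $\bR^n$ and a tangent cone isometric to
$\bR^n$.
\end{theorem}

The third is the area formula. On
$\Delta^k=\{t\in\bR^{k+1}\mid t_i\geq0,\ \sum t_i=1\}$ we use the
coordinates $t_1,\ldots,t_k$ and the measure $dt=dt_1\cdots dt_k$.
Tangent vectors are written $h=(h_0,\ldots,h_k)$, with $\sum h_i=0$. The
\emph{Jacobian} of a seminorm on $\bR^k$ is the Lebesgue measure of the
Euclidean unit ball divided by that of the unit ball of the seminorm. It
is monotone in the seminorm. For a linear map $L$ into a Euclidean
space, the Jacobian of $h\mapsto|Lh|$ is $\sqrt{\det L^TL}$.

\begin{theorem}[Kirchheim \cite{Ki}]\label{t:area}
Let $\sigma\co\Delta^k\to X$ be a Lipschitz map to a metric space. For
almost every $t$, the limit
\[ |h|_t=\lim_{r\to0^+}\frac{d(\sigma(t+rh),\sigma(t))}{r} \]
exists for all $h$ and defines a seminorm. Let $J_\sigma(t)$ be its
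Jacobian. Then for every Borel function $\psi\geq0$ on $X$,
\[ \int_{\Delta^k}\psi(\sigma(t))J_\sigma(t)\,dt
   =\int_X\psi(x)\,\#\sigma^{-1}(x)\,d\cH^k(x). \]
\end{theorem}

In particular $\Vol(\sigma)=\int J_\sigma\,dt$, and $J_\sigma$ vanishes
almost everywhere on the preimage of an $\cH^k$--null set.

\subsection{Barycentric simplices}\label{ss:bar}
Let $X$ be a proper CAT$(-1)$ space. For $y\neq x$ we write
$\angle_x(p,y)$ for the Alexandrov angle, with the convention that it
equals $\pi$ when $p=x$.

\begin{lemma}\label{l:hinge}
Let $p,x,y\in X$, with $r=d(x,y)>0$. Then
\[ e^{d(y,p)}\geq e^{d(x,p)}\bigl(\cosh r-\sinh r\,\cos\angle_x(p,y)\bigr). \]
The right derivative of $e^{d(\cdot,p)}$ at $x$, along the geodesic from
$x$ to $y$, is $-e^{d(x,p)}\cos\angle_x(p,y)$.
\end{lemma}
\begin{proof}
If $p=x$ both statements are clear. Otherwise the second is the first
variation formula \cite[II.3.6]{BH}. For the first, choose
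$\bar p,\bar x,\bar y\in\bH^2$ with $d(\bar x,\bar p)=d(x,p)$,
$d(\bar x,\bar y)=r$, and angle $\angle_x(p,y)$ at $\bar x$. Then
$d(y,p)\geq d(\bar y,\bar p)$ by \cite[II.1.7]{BH}. Let $b$ be the
Busemann function of the ray from $\bar x$ through $\bar p$, normalized
by $b(\bar x)=0$. Since $b$ is $1$--Lipschitz and $b(\bar p)=-d(x,p)$,
we have $d(\bar y,\bar p)\geq d(x,p)+b(\bar y)$. Finally
$e^{b(\bar y)}=\cosh r-\sinh r\cos\angle_x(p,y)$.
\end{proof}

Fix $x_0,\ldots,x_k\in X$ and put $f_i=e^{d(\cdot,x_i)}$, so that
$F_t=\sum t_if_i$. For $y\neq x$ set
\[ V_t(x,y)=\sum_i t_if_i(x)\cos\angle_x(x_i,y). \]
Summing the inequalities of Lemma \ref{l:hinge} gives, for $r=d(x,y)$,
\begin{equation}\label{e:support}
F_t(y)\geq F_t(x)\cosh r-V_t(x,y)\sinh r.
\end{equation}
The function $F_t$ is continuous and proper, so it has a minimum point
$x$. The derivative formula in Lemma \ref{l:hinge} shows that at such a
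point
\begin{equation}\label{e:critical}
V_t(x,y)\leq0\quad\text{for all }y\neq x.
\end{equation}
Together with \eqref{e:support}, this gives
\begin{equation}\label{e:strong}
F_t(y)\geq F_t(x)\cosh d(x,y)\quad\text{for all }y.
\end{equation}
Hence the minimum point is unique, and Definition \ref{d:bar} makes
sense. We denote the minimum point by $\sigma(t)$ and the minimum value
by $\Phi(t)$. Note that $\Phi\geq1$.

\begin{lemma}\label{l:basic}
The barycentric simplex $\sigma$ has the following properties.
\begin{enumerate}
\item\label{i:tanh} If $x=\sigma(t)$ and $y=\sigma(t')$ are distinct,
  then $\tanh d(x,y)\leq V_{t'}(x,y)/F_{t'}(x)$.
\item\label{i:lip} The map $\sigma$ is Lipschitz.
\item\label{i:convex} Every fiber of $\sigma$ is a convex subset of
  $\Delta^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=d(x,y)$. Apply \eqref{e:strong} to $F_{t'}$ and its minimum point
$y$, and then use \eqref{e:support}:
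\[ F_{t'}(x)\geq F_{t'}(y)\cosh r
   \geq F_{t'}(x)\cosh^2r-V_{t'}(x,y)\sinh r\cosh r. \]
This rearranges to \eqref{i:tanh}.

By \eqref{e:strong}, $\cosh d(\sigma(t),x_0)\leq\max_if_i(x_0)$. So the
image of $\sigma$ is bounded, and the $f_i$ are bounded on it by some
$C$. By \eqref{i:tanh} and \eqref{e:critical},
\[ \tanh r\leq V_{t'}(x,y)-V_t(x,y)\leq C\sum_i|t_i'-t_i|. \]
Since $r$ is bounded, \eqref{i:lip} follows.

The fiber over $x$ is cut out by the inequalities $F_t(x)\leq F_t(y)$,
for $y\in X$. These are linear in $t$, which proves \eqref{i:convex}.
\end{proof}

The vertices of $\sigma$ are $x_0,\ldots,x_k$, its faces are the
barycentric simplices on the corresponding vertices, and the
construction commutes with isometries.

Now let $Y$ be a complete, locally compact, connected, locally
CAT$(-1)$ space. Its universal cover $\pi\co X\to Y$ is a proper
CAT$(-1)$ space \cite[II.4.1]{BH}. To \emph{straighten} a singular
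simplex of $Y$, lift it to $X$, replace the lift by the barycentric
simplex with the same ordered vertices, and project. This defines a
chain map which does not increase the $l^1$--norm. Geodesic homotopies
in $X$ are equivariant and compatible with faces, so this map is chain
homotopic to the identity. Gromov norms may therefore be computed using
cycles $\sum a_j\,\pi\circ\sigma_j$ in which each $\sigma_j$ is
barycentric.

\section{Main result}\label{s:main}
In this section we prove Theorem \ref{t:simplex} and deduce Theorem
\ref{t:main}. We compare a barycentric simplex with its models twice,
first globally and then infinitesimally. Keep the notation of Subsection
\ref{ss:bar}, with $k\geq2$.

Let $x$ be a regular point which is not a vertex. Give $\bR\oplus T_x$
the Lorentzian form $\langle(a,v),(a',v')\rangle=aa'-v\cdot v'$, and
realize hyperbolic space as the upper sheet of
$\{\langle z,z\rangle=1\}$. The vertices of $S_x$ are represented by the
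null vectors
\[ \xi_i=f_i(x)\,(1,u_i). \]
For $t\in\bR^{k+1}$ put
\[ w_t=\sum_it_if_i(x)u_i,\qquad
   \xi_t=\sum_it_i\xi_i=(F_t(x),w_t). \]
For $t\in\Delta^k$ we have $|w_t|\leq F_t(x)$, and we define
\[ \Phi_x(t)=\sqrt{F_t(x)^2-|w_t|^2},\qquad
   D(x)=\bigl|\det\bigl(\langle\xi_i,\xi_j\rangle\bigr)_{i,j=0}^k\bigr|^{1/2}. \]
If $y\neq x$, and $u\in T_x$ is the unit vector pointing to $y$, then
\begin{equation}\label{e:Vw}
V_t(x,y)=w_t\cdot u.
\end{equation}

\begin{lemma}\label{l:global}
For every regular point $x$ which is not a vertex, $\Phi\geq\Phi_x$ on
all of $\Delta^k$. Consequently
\[ D(x)\int_{\Delta^k}\frac{dt}{\Phi(t)^{k+1}}\leq\Vol(S_x). \]
\end{lemma}
\begin{proof}
Let $y\in X$ and $r=d(x,y)$. By \eqref{e:support} and \eqref{e:Vw},
\[ F_t(y)\geq F_t(x)\cosh r-|w_t|\sinh r
   \geq\sqrt{F_t(x)^2-|w_t|^2}. \]
The second step is the inequality
$a\cosh r-b\sinh r\geq\sqrt{a^2-b^2}$, valid for $a\geq b\geq0$. Taking
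$y=\sigma(t)$ gives $\Phi(t)\geq\Phi_x(t)$.

If the $\xi_i$ are linearly dependent then $D(x)=0$, and there is
nothing more to prove. Otherwise they span a subspace of signature
$(1,k)$, and $\bar\sigma(t)=\xi_t/\Phi_x(t)$ is a diffeomorphism from
the interior of $\Delta^k$ to the interior of $S_x$. Compute
determinants with respect to a Lorentz orthonormal basis of this
subspace. The hyperbolic volume form pulls back to
\[ \bigl|\det(\bar\sigma,\partial_1\bar\sigma,\ldots,\partial_k\bar\sigma)\bigr|\,dt
 =\frac{|\det(\xi_t,\xi_1-\xi_0,\ldots,\xi_k-\xi_0)|}{\Phi_x(t)^{k+1}}\,dt
 =\frac{D(x)}{\Phi_x(t)^{k+1}}\,dt. \]
So $\Vol(S_x)=D(x)\int\Phi_x^{-(k+1)}dt$, and the second claim follows
from the first.
\end{proof}

\begin{lemma}\label{l:local}
Let $t$ be an interior point of $\Delta^k$ at which $|\cdot|_t$ is
defined. Suppose that $x=\sigma(t)$ is regular and is not a vertex. Then
$w_t=0$. The seminorm $h\mapsto|w_h|/\Phi(t)$ has Jacobian
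$D(x)/\Phi(t)^{k+1}$, and
\[ J_\sigma(t)\leq\frac{D(x)}{\Phi(t)^{k+1}}. \]
\end{lemma}
\begin{proof}
Directions of geodesics are dense in the unit sphere of $T_x$. Hence
\eqref{e:critical} and \eqref{e:Vw} give $w_t=0$, that is,
$\xi_t=(\Phi(t),0)$.

Let $h^1,\ldots,h^k$ be the coordinate vectors on $\Delta^k$, so that
$\xi_{h^i}=\xi_i-\xi_0$. Replacing $\xi_0,\ldots,\xi_k$ by
$\xi_t,\xi_{h^1},\ldots,\xi_{h^k}$ does not change the Gram determinant,
because $\sum t_i=1$. Neither does subtracting a multiple of $\xi_t$
from $\xi_{h^i}$ to obtain $(0,w_{h^i})$. Thus
\[ D(x)=\Phi(t)\sqrt{\det\bigl(w_{h^i}\cdot w_{h^j}\bigr)_{i,j=1}^k}, \]
which gives the stated Jacobian of $h\mapsto|w_h|/\Phi(t)$.

Since $w_{t+rh}=rw_h$, Lemma \ref{l:basic}\eqref{i:tanh} and
\eqref{e:Vw} give
\[ \tanh d\bigl(\sigma(t),\sigma(t+rh)\bigr)\leq\frac{r|w_h|}{F_{t+rh}(x)} \]
for small $r>0$. Letting $r$ tend to zero, we get
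$|h|_t\leq|w_h|/\Phi(t)$. The Jacobian is monotone, so the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:simplex}]
Let $R$ be the set of regular points of $\sigma(\Delta^k)$ other than
the vertices, and put $D^*=\sup_{x\in R}D(x)$. Take the supremum over
$x\in R$ in Lemma \ref{l:global}. With Theorem \ref{t:HM}, this gives
\begin{equation}\label{e:key}
D^*\int_{\Delta^k}\frac{dt}{\Phi(t)^{k+1}}
  \leq\sup_{x\in R}\Vol(S_x)\leq v_k.
\end{equation}
The set $\sigma(\Delta^k)\smallsetminus R$ is $\cH^k$--null, so
$J_\sigma$ vanishes almost everywhere on its preimage. By Lemma
\ref{l:local}, $J_\sigma\leq D^*/\Phi^{k+1}$ almost everywhere on
$\sigma^{-1}(R)$. So $\Vol(\sigma)$ is at most the left side of
\eqref{e:key}.
\end{proof}

It remains to pass from simplices to cycles. Differential forms are not
available in a singular space, so we use local degrees. Let $Y$ be a
compact connected locally CAT$(-1)$ space with universal cover
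$\pi\co X\to Y$. Let $Y^\circ$ be the open set of points having a
neighborhood homeomorphic to $\bR^n$. For $p\in Y^\circ$, the group
$H_n(Y,Y\smallsetminus p;\bZ)$ is infinite cyclic. Given
$\alpha\in H_n(Y;\bR)$, its image in $H_n(Y,Y\smallsetminus p;\bR)$ is a
real multiple of an integral generator. Let $m_\alpha(p)$ be the
absolute value of this multiple. The function $m_\alpha$ is locally
constant on $Y^\circ$.

\begin{lemma}\label{l:cover}
Let $\psi\geq0$ be a Borel function on $Y$. Suppose that
\[ \int_{\Delta^n}\psi(\pi\sigma(t))J_\sigma(t)\,dt\leq C \]
for every barycentric $n$--simplex $\sigma$ in $X$. Then for every
$\alpha\in H_n(Y;\bR)$,
\[ \int_{Y^\circ}\psi\,m_\alpha\,d\cH^n\leq C\|\alpha\|. \]
\end{lemma}
\begin{proof}
Let $\sigma$ be a barycentric $n$--simplex, and let
$q\in\pi^{-1}(Y^\circ)\smallsetminus\sigma(\partial\Delta^n)$. We first
show that the class of $\sigma$ in $H_n(X,X\smallsetminus q;\bZ)$ is
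zero or a generator.

Choose a neighborhood $B\cong\bR^n$ of $q$ which misses
$\sigma(\partial\Delta^n)$. Then $W=\sigma^{-1}(B)$ is an open subset of
the interior of $\Delta^n$. The map $\sigma\co W\to B$ is proper, and
the class in question is its degree. If this map is not onto, the degree
is zero. If it is onto, its fibers are compact and convex by Lemma
\ref{l:basic}\eqref{i:convex}. The Vietoris--Begle theorem
\cite[6.9.15]{Sp} says that a surjection of compact Hausdorff spaces
with acyclic fibers induces isomorphisms in \v{C}ech cohomology. Apply
it to the one-point compactifications of $W$ and $B$. We find that
$H^n_c(B;\bZ)\to H^n_c(W;\bZ)$ is an isomorphism, so the degree is
$\pm1$.

Now represent $\alpha$ by $\sum a_j\,\pi\circ\sigma_j$, with each
$\sigma_j$ barycentric. The sets $\pi\sigma_j(\partial\Delta^n)$ are
$\cH^n$--null, since the $\sigma_j$ are Lipschitz. Let $p\in Y^\circ$
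lie outside them. The class of $\pi\circ\sigma_j$ at $p$ is the sum of
the classes of $\sigma_j$ at the points of
$\pi^{-1}(p)\cap\sigma_j(\Delta^n)$. Hence
\[ m_\alpha(p)\leq\sum_j|a_j|\;\#\bigl(\pi^{-1}(p)\cap\sigma_j(\Delta^n)\bigr). \]
Multiply by $\psi$ and integrate. Since $\pi$ is a local isometry,
Theorem \ref{t:area} gives
\[ \int_{Y^\circ}\psi\,m_\alpha\,d\cH^n
   \leq\sum_j|a_j|\int_{\sigma_j(\Delta^n)}\psi\circ\pi\,d\cH^n
   \leq C\sum_j|a_j|. \]
Take the infimum over all such cycles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $S\subset Y$ be the singular set. An open subset of $Y$ homeomorphic
to a ball either meets $Y\smallsetminus S$ and has dimension $n$, or
lies in $S$ and has smaller dimension. So $\dim Y=n$ by Theorem
\ref{t:LN}. The same theorem shows that $\cH^n$--almost every point of
$Y$ lies in $Y^\circ$, and that $\cH^n$--almost every point of $X$ is
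regular. By Theorem \ref{t:simplex}, the hypothesis of Lemma
\ref{l:cover} holds with $\psi=1$ and $C=v_n$.

Since $\dim S\leq n-1$, the set $Y\smallsetminus S$ is dense in
$Y^\circ$. The locally constant function $m_{[Y]}$ equals $1$ on
$Y\smallsetminus S$, and therefore on all of $Y^\circ$. Thus
\[ \Vol(Y)=\int_{Y^\circ}m_{[Y]}\,d\cH^n\leq v_n\|Y\|. \qedhere \]
\end{proof}

\section{Horospheres and the case of equality}\label{s:riem}
In this section $M$ is a closed oriented Riemannian $n$--manifold with
$K\leq-1$, and $\pi\co X\to M$ is its universal cover. Here the loss in
Lemma \ref{l:local} can be computed exactly. We show that it has a
definite size wherever the curvature is not constantly $-1$ and the
simplex is not thin.

For a unit vector $u\in T_xX$, let $b_u$ be the Busemann function of the
ray with initial vector $u$. Let $U(u)$ be the Hessian of $b_u$ at $x$,
restricted to $u^\perp$, so that $\kappa(u)=\det U(u)$. We use the
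following standard facts (see \cite{HI}). The function $b_u$ is $C^2$,
and $U(u)\geq I$. The operator $U(u)$ depends continuously on $u$; this
is the continuity of the stable distribution of the geodesic flow. Along
a unit speed geodesic $\gamma$, the operators $U=U(\dot\gamma)$ satisfy
the Riccati equation
\[ U'=U^2+R(\cdot,\dot\gamma)\dot\gamma. \]

\begin{lemma}\label{l:ricci}
We have $\kappa(u)\geq1$. If $\kappa(u)=1$, then $\Ric(u,u)=-(n-1)$.
\end{lemma}
\begin{proof}
The first claim follows from $U(u)\geq I$, and equality forces $U(u)=I$.
In that case let $\gamma$ be the geodesic with $\dot\gamma(0)=u$. Since
$U\geq I$ along all of $\gamma$, we have $U'(0)=0$. The Riccati equation
then gives $R(\cdot,u)u=-I$ on $u^\perp$.
\end{proof}

Let $\sigma$ be a barycentric $n$--simplex in $X$, and write
$d_i=d(\cdot,x_i)$. Let $\Omega$ be the open set of interior points
$t\in\Delta^n$ such that $x=\sigma(t)$ is not a vertex. Outside
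$\Omega$, the Jacobian $J_\sigma$ vanishes almost everywhere. For
$t\in\Omega$ define, at the point $x$,
\[ s_i=\frac{t_if_i(x)}{\Phi(t)},\qquad
   Q=\sum_is_i\,u_i\otimes u_i,\qquad
   A=\sum_is_i\nabla^2d_i. \]
Then $s=(s_0,\ldots,s_n)$ lies in the interior of $\Delta^n$, and
$\mathrm{tr}\,Q=1$. Since $u_i=-\nabla d_i$ and $\nabla F_t(x)=0$, we
also have $\sum s_iu_i=0$.

\begin{lemma}\label{l:gain}
The map $\sigma$ is smooth on $\Omega$, and $Q+A\geq I$ there. Moreover
\[ \int_\Omega\Bigl(\prod_i\kappa(u_i)^{s_i}\Bigr)J_\sigma\,dt\leq v_n. \]
\end{lemma}
\begin{proof}
The function $d_i-b_{u_i}$ has a minimum at $x$, because $x_i$ lies on
the ray defining $b_{u_i}$. So $\nabla^2d_i\geq\nabla^2b_{u_i}$ at $x$.
It follows that the operator $H_i=u_i\otimes u_i+\nabla^2d_i$ satisfies
$H_i\geq I$ and $\det H_i\geq\kappa(u_i)$. Now $Q+A=\sum s_iH_i$, and
$\log\det$ is concave. Hence $Q+A\geq I$ and
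\[ \det(Q+A)\geq\prod_i\kappa(u_i)^{s_i}. \]

At $x$ we have $\nabla^2F_t=\Phi(t)(Q+A)$, which is invertible. The
implicit function theorem, applied to $\nabla F_t(\sigma(t))=0$, shows
that $\sigma$ is smooth on $\Omega$, with
\[ d\sigma(h)=(Q+A)^{-1}w_h/\Phi(t). \]
By the Jacobian computation in Lemma \ref{l:local},
\begin{equation}\label{e:exact}
J_\sigma(t)\det(Q+A)=\frac{D(x)}{\Phi(t)^{n+1}}.
\end{equation}
The integral of the right side over $\Omega$ is at most $v_n$, by
\eqref{e:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:horo}]
Since $\prod\kappa(u_i)^{s_i}\geq\kappa_{\min}(\pi(x))$, Lemma
\ref{l:gain} allows us to apply Lemma \ref{l:cover} with
$\psi=\kappa_{\min}$, $C=v_n$ and $\alpha=[M]$.
\end{proof}

The function $\kappa_{\min}$ may equal $1$ at a point where the
curvature is not constant. For the case of equality we therefore need to
know that the $u_i$ usually span the tangent space in a uniform way. The
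following lemma is proved in Appendix \ref{a:thin}.

\begin{lemma}\label{l:thin}
Let $n\geq3$ and $\eta>0$. There is $\lambda>0$ such that every
barycentric $n$--simplex $\sigma$ in $X$ satisfies
\[ \int_{\{t\in\Omega\,\mid\,\det Q<\lambda\}}J_\sigma\,dt\leq\eta. \]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
The inequality follows from Theorem \ref{t:horo}, and in particular
$\|M\|>0$. If $K\equiv-1$, equality holds by \eqref{e:GT}. If $n=2$,
then $v_2\|M\|=2\pi|\chi(M)|=\int_M|K|$, and the converse is clear.

Suppose then that $n\geq3$ and $K\not\equiv-1$. The symmetric form
$E=-\Ric-(n-1)g$ is positive semidefinite and is not identically zero.
Choose a closed ball $O\subset M$ of positive radius on which $E$
nowhere vanishes. Fix $\eta$ with $0<\eta<\Vol(O)/\|M\|$, and let
$\lambda$ be given by Lemma \ref{l:thin}.

Consider all tuples $(p,s,u_0,\ldots,u_n)$ in which $p\in O$,
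$s\in\Delta^n$, the $u_i$ are unit vectors at $p$, and
$\det(\sum s_iu_i\otimes u_i)\geq\lambda$. They form a compact set, on
which $\prod\kappa(u_i)^{s_i}$ is continuous and at least $1$. Suppose
it equals $1$ at some tuple. By Lemma \ref{l:ricci}, $E(u_i,u_i)=0$
whenever $s_i>0$. These $u_i$ lie in the kernel of $E$, because $E$ is
semidefinite, and they span $T_pM$. This contradicts the choice of $O$.
So there is $c>0$ such that $\prod\kappa(u_i)^{s_i}\geq1+c$ for all
these tuples.

Let $\psi$ equal $1+c$ on $O$ and $1$ elsewhere. For any barycentric
$n$--simplex $\sigma$ and any $t\in\Omega$, we have
$\psi(\pi\sigma(t))\leq\prod\kappa(u_i)^{s_i}$ if $\det Q\geq\lambda$.
If $\det Q<\lambda$, the same inequality holds after adding $c$ to the
right side. Lemmas \ref{l:gain} and \ref{l:thin} now give
\[ \int_{\Delta^n}\psi(\pi\sigma(t))J_\sigma(t)\,dt\leq v_n+c\eta. \]
By Lemma \ref{l:cover},
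\[ \Vol(M)+c\,\Vol(O)\leq v_n\|M\|+c\eta\|M\|. \]
Since $\eta\|M\|<\Vol(O)$, we conclude that $\Vol(M)<v_n\|M\|$.
\end{proof}

\appendix
\section{The thin part of a simplex}\label{a:thin}
Here we prove Lemma \ref{l:thin}, in the notation of Section
\ref{s:riem}. We reparametrize the simplex by $s$, which leads to the
determinant quotient of Besson, Courtois and Gallot \cite{BCG95}.

\begin{proof}[Proof of Lemma \ref{l:thin}]
Let $N$ be the square matrix with columns $\sqrt{s_i}\,(1,u_i)$. Since
$\sum s_i=1$ and $\sum s_iu_i=0$, the matrix $NN^T$ is block diagonal,
with blocks $1$ and $Q$. Therefore
\begin{equation}\label{e:detQ}
\det Q=s_0\cdots s_n\,\det(u_1-u_0,\ldots,u_n-u_0)^2.
\end{equation}
If $\det Q=0$, then the $\xi_i$ are dependent, and $J_\sigma=0$ by
\eqref{e:exact}. So we may restrict attention to the open set
$\Omega'\subset\Omega$ where $\det Q>0$. There the eigenvalues
$q_1\geq\cdots\geq q_n$ of $Q$ are positive with sum $1$. By Lemma
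\ref{l:gain}, $A\geq I-Q>0$.

The smooth map $t\mapsto s$ is injective on $\Omega'$. Indeed,
$x=\sigma(t)$ is a critical point of the convex function $\sum s_id_i$,
whose Hessian $A$ at $x$ is positive definite. So $x$ is the unique
minimum point of this function, and is determined by $s$. Then $t$ is
determined as well, since $t_i$ is proportional to $s_i/f_i(x)$.

Differentiating $\sum s_i\nabla d_i(\sigma(t))=0$ gives
$A\,d\sigma=\sum u_i\,ds_i$. Take determinants and use \eqref{e:detQ}:
\begin{equation}\label{e:bcg}
J_\sigma\leq G\cdot\frac{|\det(\partial s/\partial t)|}{\sqrt{s_0\cdots s_n}},
\qquad\text{where }G=\frac{\sqrt{\det Q}}{\det(I-Q)}.
\end{equation}
For $j\geq2$ we have $q_j\leq\frac12$, so
$\det(I-Q)\geq2^{1-n}(1-q_1)$. Since $n\geq3$, we also have
$\sqrt{\det Q}\leq\sqrt{q_2q_3}\leq1-q_1$. Hence
\begin{equation}\label{e:G}
G\leq2^{n-1}\min\Bigl\{1,\ \frac{\sqrt{\det Q}}{1-q_1}\Bigr\}.
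\end{equation}

Let $\nu$ be the finite measure $(s_0\cdots s_n)^{-1/2}ds$ on
$\Delta^n$. For $\epsilon>0$, let $Z_\epsilon$ be the set of
$s\in\Delta^n$ such that $|\sum\delta_is_i|\leq\epsilon$ for some choice
of signs $\delta_i=\pm1$. As $\epsilon\to0$, these sets decrease to a
finite union of hyperplane sections. So $\nu(Z_\epsilon)\to0$.

We claim that $s\in Z_\epsilon$ whenever $1-q_1\leq\epsilon$. Let $e$ be
a unit eigenvector for $q_1$, put $c_i=u_i\cdot e$, and choose signs
with $c_i=\delta_i|c_i|$. Then $\sum s_ic_i=0$ and $\sum s_ic_i^2=q_1$,
so
\[ \Bigl|\sum_i\delta_is_i\Bigr|=\Bigl|\sum_i\delta_is_i(1-|c_i|)\Bigr|
   \leq\sum_is_i(1-c_i^2)=1-q_1. \]
This proves the claim.

Thus, where $\det Q<\lambda$, either $s\in Z_\epsilon$ or
$G\leq2^{n-1}\sqrt\lambda/\epsilon$. By \eqref{e:bcg}, \eqref{e:G} and
the injectivity of $t\mapsto s$,
\[ \int_{\{t\in\Omega\,\mid\,\det Q<\lambda\}}J_\sigma\,dt
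   \leq2^{n-1}\Bigl(\nu(Z_\epsilon)+\frac{\sqrt\lambda}{\epsilon}\,\nu(\Delta^n)\Bigr). \]
The right side does not depend on $\sigma$. It is at most $\eta$ if we
choose first $\epsilon$ and then $\lambda$ small enough.
\end{proof}

\end{document}
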